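\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{quest}[theorem]{Question}

\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Herm}{Herm}

\begin{document}

\title{The signature of symplectic 4--manifolds with Kodaira dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

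\begin{abstract}
Baldridge and Li realized every admissible triple of signature, first Betti number and degeneracy by a minimal symplectic 4--manifold of Kodaira dimension 1. Their theorem leaves the region of positive signature undecided. We prove that this region is empty, so a triple is realized if and only if it is admissible. Equivalently, Gompf's conjecture $\chi\ge0$ and the symplectic Bogomolov--Miyaoka--Yau inequality hold in Kodaira dimension 1. The proof uses non-abelian monopoles to produce instantons of large rank.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\omega)$ be a closed, connected, minimal symplectic 4--manifold with canonical class $K$. Its Kodaira dimension $\kappa$ is $-\infty$ if one of the numbers $K^2$ and $K\cdot[\omega]$ is negative. It is $0$ if both vanish, $1$ if $K^2=0<K\cdot[\omega]$, and $2$ if both are positive. By definition, blowing up does not change $\kappa$.

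Manifolds with $\kappa=-\infty$ are rational or ruled \cite{Liu}, and their Euler characteristic can be negative. When $\kappa\ge0$, Gompf's conjecture predicts $\chi\ge0$ and the symplectic Bogomolov--Miyaoka--Yau (BMY) conjecture predicts $\chi\ge3\sigma$. See \cite[Problem 4.90]{K3}, and \cite{JP} for a recent discussion. For $\kappa=0$ both inequalities follow from the Betti number bounds of Bauer \cite{Bauer} and Li \cite{Li}. There are no such bounds for $\kappa=1$, where every finitely presented group occurs as a fundamental group \cite{Gompf}.

If $K^2=2\chi+3\sigma$ vanishes, the Todd genus, which is an integer, satisfies
\begin{equation}\label{eq:chih}
\chi_h=\tfrac12(1-b_1+b_+)=\tfrac1{12}\chi=-\tfrac18\sigma .
\end{equation}
So for minimal manifolds with $\kappa=1$ both conjectures say that $\sigma\le0$. Baldridge and Li described the geography on that side of the line $\sigma=0$, in the following terms.

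\begin{defn}
The \emph{degeneracy} $d(M,\omega)$ is the dimension of the kernel of $\cup[\omega]\colon H^1(M;\BR)\to H^3(M;\BR)$. A triple of integers $(a,b,c)$ is \emph{admissible} if
\[
a\le0,\qquad 8\mid a,\qquad 0\le c\le b,\qquad 2\mid b-c,\qquad b\ge 2+a/4 .
\]
\end{defn}

\begin{theorem}[Baldridge--Li \cite{BL}]\label{thm:BL}
Every admissible triple equals $(\sigma(M),b_1(M),d(M,\omega))$ for some minimal symplectic 4--manifold $(M,\omega)$ with $\kappa=1$.
\end{theorem}

They point out that the only triples left over would come from counterexamples to the BMY inequality. Our main theorem says that there are none.

\begin{theorem}\label{thm:main}
Every closed minimal symplectic 4--manifold with $\kappa=1$ has $\sigma\le0$. Consequently, a triple of integers equals $(\sigma(M),b_1(M),d(M,\omega))$ for such a manifold if and only if it is admissible.
\end{theorem}

From a manifold with $\sigma>0$ we will produce an instanton of negative energy. The model is the argument of Mumford and Reider in algebraic geometry, which plays a nontrivial extension against Bogomolov's inequality. Here we extend by line bundles many times, and each extension is replaced by a cobordism of non-abelian monopoles.

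In rank two this cobordism is due to Pidstrigach--Tyurin \cite{PT} and Okonek--Teleman \cite{OT}, and counting instantons together with harmonic spinors also goes back to Pidstrigach and Tyurin. Feehan and Leness developed the analysis \cite{FL1}. They have a program to prove the BMY inequality by deducing the existence of a rank two instanton from monopoles \cite{FL2,FL3}. Invariants from instantons of higher rank were defined by Kronheimer \cite{Kr}. Zentner \cite{Ze} set up the $PU(n)$ monopole equations, described their reducible solutions, and gave evidence that only those with the spinor in a line bundle contribute. Mochizuki \cite{Mo} has an algebraic counterpart. The usual obstacle in such arguments is bubbling at reducible solutions. We remove the unwanted reducible solutions by a large nonlocal perturbation, so no gluing theorem is needed.

\section{An important inequality}\label{sec:ineq}

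In Section~\ref{sec:proof} we will deduce Theorem~\ref{thm:main} by applying the following inequality to branched covers. This section fixes the data for its proof, and Sections~\ref{sec:inst} and~\ref{sec:red} contain the gauge theory.

\begin{theorem}\label{thm:ineq}
Let $(X,\omega)$ be a closed, connected, minimal symplectic 4--manifold with $K^2=0$, with $\chi_h$ even, and with $[\omega]$ integral. Suppose that $X$ contains a symplectic product $R=T\times\Sigma$, where $T$ is a torus and $\Sigma$ is a compact connected surface of genus $N\ge2$ with nonempty boundary. Then
\[
N\chi_h+K\cdot[\omega]+2\ge0 .
\]
\end{theorem}

Fix such an $X$ and a lift $w\in H^2(X;\BZ)$ of $[\omega]$. Products of circles in $T$ with a standard system of circles in $\Sigma$ give Lagrangian tori in $R$ whose dual classes $y_j,z_j$, for $1\le j\le N$, satisfy
\[
y_i\cdot z_j=\delta_{ij},\qquad y_i\cdot y_j=z_i\cdot z_j=0 .
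\]
These classes are orthogonal to $w$, to $K$ and to $[T]$. Their existence shows that $b_+\ge2$.

A compatible almost complex structure $J$ determines a metric. Write $\xi^+$ for the self-dual part of the harmonic representative of a class $\xi$. Call $e\in H^2(X;\BZ)$ \emph{effective} if it is dual to a finite, possibly empty, sum of closed $J$--holomorphic curves. Call $e$ \emph{special} if $e$ is effective and $K-e$ is effective up to torsion. A nonzero effective class has $w\cdot e>0$.

\begin{lemma}\label{lem:J}
One can choose $J$ so that:
\begin{enumerate}
\item every special class satisfies $e^2=K\cdot e=e\cdot y_j=e\cdot z_j=0$;
\item $\xi^+\ne0$ for every nonzero $\xi\in H^2(X;\BQ)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the compatible $J$ which equal a fixed product structure on $R$. We show that both properties are generic among these.

A simple connected curve $C$ contained in $R$ is a fiber $T\times\{p\}$, because $\Sigma$ has boundary. For generic $J$ every other simple curve is regular \cite[Chapter 2]{We}, so its genus satisfies $g-1-K\cdot C\ge0$. Adjunction then gives $C^2\ge2g-2-K\cdot C\ge g-1$. If $C^2=-1$, then $C$ is an embedded sphere, contrary to minimality. Hence $C^2\ge0$ always, and any two effective classes have nonnegative product.

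Let $e$ be special. All three terms of $e^2+2e\cdot(K-e)+(K-e)^2=0$ are nonnegative, so $e^2=K\cdot e=0$. In the same way $K\cdot[T]=0$ gives $e\cdot[T]=0$. By positivity of intersections, each curve in $e$ is a fiber or is disjoint from $R$. This proves (1).

For fixed $\xi\neq0$ the condition $\xi^+=0$ is closed, so for (2) it suffices to show that it has empty interior. Suppose that the harmonic representative $\alpha$ of $\xi$ is anti-self-dual. Take a self-dual harmonic form $\gamma\notin\BR\omega$. On an open set where $\gamma=f\omega$ the function $f$ is locally constant, so by unique continuation there is no such nonempty set. Likewise $\alpha$ vanishes on no open set. Hence there is a bundle map $m\colon\Lambda^-\to\omega^\perp\subset\Lambda^+$, supported outside $R$, with $\int\langle m\alpha,\gamma\rangle\ne0$. Replacing $\Lambda^-$ by the graph of $tm$ keeps $\omega$ self-dual, and so gives a path of compatible structures. If $\xi$ had anti-self-dual representatives $\alpha+da_t$ along this path, differentiation would give $d^+\dot a=m\alpha$. This is impossible, because the image of $d^+$ is orthogonal to $\gamma$.
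\end{proof}

Fix this $J$, and let $S^+=\underline{\BC}\oplus K^{-1}$ and $S^-$ be the canonical spinor bundles, with their canonical spin$^c$ connection. A unitary connection $A$ on a Hermitian bundle $V$ gives a Dirac operator $D_A$ from $S^+\otimes V$ to $S^-\otimes V$. Let
\[
I(V,V')=\int_X\ch(V^*\otimes V')\operatorname{td}(X)
\]
be the complex index of the Dirac operator coupled to $V^*\otimes V'$. If $V$ has rank $n$, then $I(V,V)=n^2\chi_h-\Delta(V)$, where $\Delta(V)=2nc_2(V)-(n-1)c_1(V)^2$.

We use the same symbol for a line bundle and its Chern class. Since $\chi_h$ and $w^2+K\cdot w$ are even, we may put
\[
L_1=w+y_1-\Big(1+\frac{\chi_h+w^2+K\cdot w}{2}\Big)z_1,\qquad
L_j=y_j-\frac{\chi_h}{2}z_j\quad(2\le j\le N),
\]
and $E_n=L_1\oplus\dots\oplus L_n$. For distinct $i,j\ge2$, Riemann--Roch gives
\begin{equation}\label{eq:I}
I(L_i,L_j)=0,\qquad I(L_1,L_j)=-1,\qquad I(L_j,L_1)=-1-K\cdot w .
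\end{equation}
We will use that $c_1(E_n)\cdot z_1=1$ and that, by \eqref{eq:I},
\begin{equation}\label{eq:Delta}
\Delta(E_N)=(N-1)(N\chi_h+K\cdot w+2).
\end{equation}

Let $\cH$ be the bundle of traceless Hermitian endomorphisms of $S^+$. Clifford multiplication identifies $\cH$ with $i\Lambda^+$, so a section of $\cH$ has a \emph{harmonic part}, which we regard as a real self-dual form. The section $\Omega=\operatorname{diag}(1,-1)$ corresponds to a constant multiple of $\omega$. Let $\Theta_A\in\cH\otimes\Herm(V)$ be Clifford multiplication by $F_A^+$. The Weitzenb\"ock formula is
\[
D_A^*D_A=\nabla_A^*\nabla_A+\Theta_A+(\text{a fixed endomorphism of }S^+).
\]
For $\phi\in S^+\otimes V$, let $\mu(\phi)$ be the component of $\phi\otimes\phi^*$ in $\cH\otimes\Herm(V)$. The trace $\tr$ and the trace-free part $(\ )_0$ always refer to the factor $V$. If $\lambda_1,\lambda_2$ are the singular values of $\phi$, then
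\[
\langle\mu(\phi)\phi,\phi\rangle=|\phi|^4-\tfrac12(\lambda_1^4+\lambda_2^4),\qquad
\langle(\tr\mu(\phi))\phi,\phi\rangle=\tfrac12(\lambda_1^2-\lambda_2^2)^2 .
\]
Hence, for any $n\ge1$ and whatever the rank of $V$,
\begin{equation}\label{eq:proper}
\big\langle\big(\mu(\phi)-\tfrac1n\tr\mu(\phi)\big)\phi,\phi\big\rangle\ge\tfrac{n-1}{2n}|\phi|^4 .
\end{equation}

The Seiberg--Witten equations on a line bundle $e$, with parameter $\eta\in C^\infty(\cH)$, are
\begin{equation}\label{eq:SW}
D_B\psi=0,\qquad\Theta_B=\mu(\psi)-\eta .
\end{equation}
Their moduli space is compact. For generic $\eta$ it consists of regular solutions with $\psi\ne0$ and has dimension $e^2-K\cdot e$.

\begin{theorem}[Taubes \cite{T1}, {\cite[Theorem 1.3]{T2}}]\label{thm:T}
On a closed symplectic 4--manifold with $b_+>1$ and any compatible $J$, the following hold.
\begin{enumerate}
\item For $e=0$ and generic $\eta$, the number of solutions of \eqref{eq:SW} modulo gauge is odd.
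\item If $e$ is not effective, there is no solution for $\eta=r\Omega$ with $r$ large.
\item If $K-e$ is not effective, there is no solution for $\eta=\eta_0-r\Omega$ with $r$ large. Here $\eta_0$ is a fixed section coming from the curvature of $K$.
\end{enumerate}
\end{theorem}

Part (3) is part (2) for the conjugate spin$^c$ structure. By (1) and (3), the class $0$ is special.

\section{Instantons with spinors}\label{sec:inst}

In this section we define numbers $Z_n\in\BZ/2$ which count instantons on $E_n$ carrying $n-1$ harmonic spinors. Fix $2\le n\le N$, and fix smooth unitary connections $\theta$ on $\det E_n$ and $B_j$ on $L_j$ for $2\le j\le n$.

A \emph{configuration} $x=(E,A,\phi_2,\dots,\phi_n)$ consists of:
\begin{itemize}
\item a Hermitian bundle $E$ of rank $n$ whose \emph{level} $\ell=c_2(E_n)-c_2(E)$ is nonnegative;
\item a $W^{1,6}$ unitary connection $A$ on $E$ such that $(\det E,\det A)\cong(\det E_n,\theta)$;
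\item spinors $\phi_j\in W^{1,6}(S^+\otimes L_j^*\otimes E)$ of $L^2$ norm one.
\end{itemize}
We work modulo $W^{2,6}$ bundle isomorphisms and modulo a constant phase on each $\phi_j$. The equations are
\begin{equation}\label{eq:main}
(\Theta_A)_0=s\,\mu(\phi_n)_0+\fp_1,\qquad D_A\phi_j=\fp_j\quad(2\le j\le n),
\end{equation}
where $\fp=(\fp_1,\dots,\fp_n)$ is a perturbation term. In the \emph{instanton problem} $s=0$. In the \emph{monopole problem} $s\in[0,\infty)$ is one more unknown.

The anti-self-duality operator on $\mathfrak{su}(E)$ has index $2\Delta(E)-2(n^2-1)\chi_h$. So the instanton problem has index
\begin{equation}\label{eq:ind}
\ind(E)=2\chi_h-2I(E,E)+2\sum_{j=2}^n\big(I(L_j,E)-1\big)=-2(n+1)\ell .
\end{equation}
Indeed, the middle expression vanishes for $E_n$ by \eqref{eq:I}, and raising the level by one adds $2n$ to $I(E,E)$ and $1$ to each $I(L_j,E)$. The monopole problem has index $\ind(E)+1$.

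We say that $x_i$ \emph{converges weakly} to $x$ if two conditions hold. First, the curvatures are bounded in $L^2$ and the spinors in $L^\infty$. Second, after the bundles are identified outside a finite set $Y$, the connections and spinors converge locally uniformly on $X\setminus Y$. In that case $F_{A_i}\to F_A$ weakly in $L^2$.

\begin{lemma}\label{lem:compact}
For solutions of \eqref{eq:main}, a bound on $\|\fp\|_{L^\infty}$ gives bounds on $s$, $\ell$, $\|\phi_j\|_{L^\infty}$ and $\|F_A\|_{L^2}$. The last bound is independent of $B_2,\dots,B_{n-1}$. Any sequence of such solutions has a subsequence of constant level which converges weakly to a configuration of the same or higher level. If the terms $\fp$ converge in $L^2$, the limit solves the limiting equations. If in addition the level is unchanged, a subsequence converges in $W^{1,6}$ modulo gauge.
\end{lemma}

\begin{proof}
Suppose that a spinor of $L^2$ norm one satisfies $|D_A\phi|\le C$ and $\langle\Theta_A\phi,\phi\rangle\ge-C|\phi|^2$. Put $v=1+|\phi|^2$. Testing the Weitzenb\"ock formula against $v^q\phi$, with $q\ge0$, gives
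\[
\int\Big(v^q|\nabla\phi|^2+\frac q2v^{q-1}|dv|^2+v^q\langle\Theta_A\phi,\phi\rangle\Big)
\le C\int\Big(v^{q+1}+v^q|\nabla\phi|+qv^{q-1/2}|dv|\Big).
\]
For $q=0$ this bounds $\|\nabla\phi\|_{L^2}$ and $\int\langle\Theta_A\phi,\phi\rangle$. The Kato and Sobolev inequalities then bound $\|v\|_{L^2}$. For $q\ge1$ it gives $\|d(v^{(q+1)/2})\|_{L^2}\le Cq\|v^{(q+1)/2}\|_{L^2}$, and Moser iteration bounds $\sup v$.

By \eqref{eq:proper} and \eqref{eq:main} we have $\langle\Theta_A\phi_n,\phi_n\rangle\ge\frac s4|\phi_n|^4-C|\phi_n|^2$. So $\sup|\phi_n|$ and $s\int|\phi_n|^4$ are bounded. Hence $s$ and $\sup|F_A^+|$ are bounded, and the first paragraph applies to the other spinors too. By Chern--Weil theory,
\begin{equation}\label{eq:CW}
\|(F_A^-)_0\|_{L^2}^2-\|(F_A^+)_0\|_{L^2}^2=\tfrac{4\pi^2}{n}\big(\Delta(E_n)-2n\ell\big).
\end{equation}
This bounds $\ell$ and $\|F_A\|_{L^2}$.

The rest is Uhlenbeck compactness for connections with bounded $F^+$, as used in \cite[Section 3]{Kr}. Outside the finite set $Y$ where energy concentrates there are local Coulomb gauges \cite{U1}. In them the system $d^*a=0$, $d^+a+(a\wedge a)^+=F^+$ and the Dirac equations give $W^{1,6}$ bounds, and hence a locally uniform limit. The limit connection has finite energy, so it extends over $Y$ in a $W^{1,2}$ Coulomb gauge \cite{U2}. The same elliptic equations show that the extension and the bounded limit spinors are in $W^{1,6}$. The spinors keep norm one because they are uniformly bounded. Only $F^-$ can concentrate, so by \eqref{eq:CW} the level rises unless $Y$ is empty. Finally, if the terms $\fp$ converge in $L^2$, then the right sides of \eqref{eq:main} converge in $L^6$. When $Y$ is empty, the elliptic estimate in Coulomb gauge relative to the limit gives convergence in $W^{1,6}$.
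\end{proof}

\begin{defn}
A \emph{perturbation} assigns terms $\fp(x)$ to the configurations of all levels, equivariantly for isomorphisms and phases, so that:
\begin{itemize}
\item on each level $\fp$ is a smooth map into $W^{1,6}$;
\item the norm $\|\fp\|=\sup_x\|\fp(x)\|_{L^\infty}$ is finite;
\item $\fp(x_i)\to\fp(x)$ in $L^2$ whenever $x_i$ converges weakly to $x$.
\end{itemize}
\end{defn}

The inclusion $W^{1,6}\subset L^6$ is compact, so the perturbed equations are Fredholm modulo gauge, with unchanged index. Lemma~\ref{lem:compact} gives the following \emph{semicontinuity}. If $\|\fp^i-\fp\|\to0$, then solutions for $\fp^i$ subconverge weakly to a solution for $\fp$. The level does not drop in the limit, and if it does not rise the convergence is strong.

Our perturbations will be built by solving linear equations. The next lemma gives their continuity.

\begin{lemma}\label{lem:linear}
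Let $A_i$ and $A$ be $W^{1,6}$ unitary connections on bundles identified outside a finite set $Y$, with $A_i\to A$ locally uniformly there.
\begin{enumerate}
\item If $u_i$ and $\nabla_{A_i}u_i$ are bounded in $L^2$, then a subsequence converges in $L^2$ to some $u\in W^{1,2}(X)$, and $\nabla_{A_i}u_i\to\nabla_Au$ weakly.
\item Let $Q_i\ge0$ be uniformly bounded endomorphisms converging almost everywhere to $Q$, and suppose $\nabla_A^*\nabla_A+Q$ is injective. If $(\nabla_{A_i}^*\nabla_{A_i}+Q_i)u_i\to f$ in $L^2$, then $u_i\to(\nabla_A^*\nabla_A+Q)^{-1}f$ in $L^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), Rellich's theorem gives convergence on compact subsets of $X\setminus Y$. The Kato and Sobolev inequalities bound $u_i$ in $L^4$, so no $L^2$ mass collects at $Y$. Points have zero $W^{1,2}$ capacity, so $u\in W^{1,2}(X)$.

In (2), a bound on $\|u_i\|_{L^2}$ gives a bound on $\|\nabla_{A_i}u_i\|_{L^2}$. Each limit from (1) then solves the limiting equation weakly on $X\setminus Y$, and hence on $X$ by capacity. This determines the limit. If $\|u_i\|_{L^2}$ were unbounded, the same argument applied to $u_i/\|u_i\|_{L^2}$ would give a nonzero element of the kernel.
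\end{proof}

A spinor \emph{generates} a bundle with connection if it lies in no proper parallel subbundle. Suppose $\phi^0\in W^{1,6}(S^+\otimes L_j^*\otimes V)$ generates $V$. For any configuration $x$, let $u\colon V\to E$ be the minimizer of
\[
\|\nabla u\|_{L^2}^2+\|u\phi^0-\phi_j\|_{L^2}^2 .
\]
Its Euler--Lagrange equation has the form in Lemma~\ref{lem:linear}(2). The operator is injective, because a parallel map which kills $\phi^0$ is zero. So $u\in W^{2,6}$ depends smoothly on $x$, and it converges in $L^2$ when $x$ converges weakly. Put $\hat u=u/\sqrt{1+|u|^2}$. Choose $W^{1,6}$ sections $\zeta$ of $\cH\otimes\Herm(V)$, $\alpha_k$ of $S^+\otimes L_k^*\otimes V$, and $\gamma_k$ of $S^-\otimes L_k^*\otimes V$. Then
\begin{equation}\label{eq:elem}
\fp_1=(\hat u\zeta\hat u^*)_0,\qquad \fp_k=\langle\phi_k,\hat u\alpha_k\rangle_{L^2}\,\hat u\gamma_k\quad(2\le k\le n)
\end{equation}
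is a perturbation, where the inner product is linear in its first variable. We call it \emph{elementary}. Its norm is at most a constant times its \emph{size} $\sup|\zeta|+\sum_k\sup|\alpha_k|\sup|\gamma_k|$. The formula makes sense for every choice of $\theta$ and the $B_j$.

\begin{defn}
A configuration is \emph{free} if some $\phi_j$ generates $E$. It is \emph{split} if there is a parallel orthogonal decomposition $E=L\oplus G$ such that $L$ is a line bundle containing $\phi_n$, the summand $G$ is irreducible and contains $\phi_2,\dots,\phi_{n-1}$, and the class $e=L-L_n$ is special.
\end{defn}

Modulo scalars, a free configuration has trivial stabilizer. At a split configuration $L\cdot z_1=0$ and $c_1(G)\cdot z_1=1$, so the only parallel subbundles are $0$, $L$, $G$ and $E$. Its stabilizer is the circle which rotates $L$. By equivariance, the monopole problem restricts to a problem on the split configurations, with values in the circle-invariant part of the target.

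Up to lower order terms, this \emph{restricted problem} consists of the Seiberg--Witten equations on $e$ and the instanton problem of rank $n-1$ on $G$. The first part has index $e^2-K\cdot e=0$. For the second, Lemma~\ref{lem:J} gives $\ch(G)=\ch(E_{n-1})-e+\ell[\mathrm{pt}]$, and therefore
\[
I(G,G)=I(E_{n-1},E_{n-1})+2w\cdot e+2(n-1)\ell,\qquad I(L_j,G)=I(L_j,E_{n-1})+\ell\quad(j\ge2).
\]
By the middle expression in \eqref{eq:ind}, the restricted problem has index
\begin{equation}\label{eq:indsplit}
-4\,w\cdot e-2n\ell .
\end{equation}
This is negative unless $e=0$ and $\ell=0$.

\begin{lemma}\label{lem:open}
Let $x_i$ converge weakly to $x$. If $x$ is free, or has irreducible connection, the same is true of $x_i$ for large $i$. If $x$ is split, then for large $i$ each $x_i$ is either free, or split with the same class $e$.
\end{lemma}

\begin{proof}
Parallel projections for $A_i$ are bounded in $C^1$ on compact subsets of $X\setminus Y$. So they subconverge to parallel projections of the same rank, which extend over $Y$ by Lemma~\ref{lem:linear}(1). This proves the first assertion.

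Suppose that $x$ is split and that no $x_i$ is free. The subbundle generated by the last spinor of $x_i$ is proper, so it converges to $L$. For large $i$ it is therefore a line bundle with the same Chern class as $L$. Its complement converges to $G$, so it is irreducible for large $i$. Each other spinor lies in a proper parallel subbundle, which can only be this complement.
\end{proof}

Call a monopole problem \emph{good} if every solution is free or split. Call an instanton problem, or a smooth family of them over $[0,1]$, \emph{good} if every solution is free. A good problem is \emph{clean} if it has no solution of positive level and no split solution with $e\ne0$. A clean problem has a compact solution space. By semicontinuity and Lemma~\ref{lem:open}, being good and being clean both persist under small changes of the perturbation.

\begin{lemma}\label{lem:clean}
A good problem can be made clean by adding finitely many elementary perturbations of arbitrarily small total size.
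\end{lemma}

\begin{proof}
Given a configuration $x$, let $V\subset E$ be the subbundle generated by $\phi_j$, and take $\phi^0=\phi_j$. At $x$ itself $u$ is the inclusion, and $\hat u$ is a constant multiple of it. If $x$ is free we can arrange $V=E$. The values of \eqref{eq:elem} at $x$ are then dense in the target of the equations. If $x$ is split we use $V=L$ and, when $n\ge3$, also $V=G$. The values then span a dense subspace of the target of the restricted problem.

Let $\ell$ be the highest level containing a solution, and suppose $\ell>0$. The solutions of that level form a compact set, and the split ones form a closed subset. So finitely many elementary perturbations span the cokernel of the restricted problem at all of these split solutions. The index \eqref{eq:indsplit} is negative. By Sard's theorem, a generic small linear combination leaves no split solution near this subset. By semicontinuity it leaves no split solution of level $\ell$ at all, and it creates no solution of higher level.

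The solutions of level $\ell$ now form a compact set of free configurations. There the index is at most $1-2(n+1)\ell<0$, so the same argument removes them. Repeat this for each lower positive level. At level $0$, apply the first step to the split solutions with $e\ne0$.
\end{proof}

The \emph{slope} of a nonzero bundle $G$ is $\xi(G)=c_1(G)/\rk G\in H^2(X;\BQ)$. Suppose $G$ is a nonzero parallel subbundle for a solution of the unperturbed instanton problem. Taking the trace of the curvature equation over $G$ gives $\xi(G)^+=\xi(E)^+$. By Lemma~\ref{lem:J} the two slopes are equal. So $c_1(G)\cdot z_1=\rk G/n$, which forces $G=E$. Thus every solution is irreducible, and this remains true for small perturbations.

\begin{defn}
For $n\ge2$, let $Z_n\in\BZ/2$ be the number of solutions of a clean instanton problem with sufficiently small perturbation. That is, $Z_n$ is the mod 2 degree of a Fredholm section of index zero with compact zero set. In rank one there is one configuration and no equation, and we put $Z_1=1$.
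\end{defn}

The number $Z_n$ does not depend on the perturbation, on $\theta$, or on the $B_j$. To compare two small perturbations, join them by a segment. To compare two choices of $\theta$ and $B_j$, join the unperturbed problems by a path. In each case we get a good family. Lemma~\ref{lem:clean} makes it clean by an addition so small that its two ends compute the two numbers in question. Its solution space is compact, so these numbers agree.

\section{Reducible monopoles}\label{sec:red}

The unperturbed monopole problem need not be good. In this section we construct a large perturbation which makes it good, and we use it to show that $Z_n=Z_{n-1}$.

Fix $n$, $\theta$ and $B_n$. The slopes of bundles of rank at most $n$ lie in a lattice $\Gamma\subset H^2(X;\BR)$. By the curvature bound in Lemma~\ref{lem:compact}, there is a finite set $\cS\subset\Gamma$ containing the slope of every nonzero parallel subbundle of every unperturbed solution, for all choices of $B_2,\dots,B_{n-1}$. We also put $\xi(E_{n-1})$ in $\cS$.

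Suppose that $E=V\oplus G$ is a parallel orthogonal decomposition, with $\phi_n$ in $V$ and $k=\rk V<n$. Let $\Pi_G$ be the projection onto $G$. On such configurations we would like to impose the equations
\begin{equation}\label{eq:model}
(\Theta_A)_0=s\,\mu(\phi_n)_0+\eta\otimes(\Pi_G)_0,\qquad D_A\phi_j=0,
\end{equation}
for some $\eta\in C^\infty(\cH)$. Put $\psi=\sqrt s\,\phi_n$. The curvature equation says that $(\Theta_{A|G})_0=0$ and
\begin{equation}\label{eq:V}
\Theta_{A|V}=\mu(\psi)-\tfrac1n\tr\mu(\psi)+\tfrac1n\Theta_\theta-\tfrac{n-k}{n}\eta .
\end{equation}
When $k=1$, this equation and $D_A\psi=0$ become \eqref{eq:SW} after $\psi$ is rescaled by $\sqrt{(n-1)/n}$. The line bundle is $e=V-L_n$ and the parameter is
\[
\eta'=\tfrac{n-1}{n}\eta-\tfrac1n\Theta_\theta+\Theta_{B_n}.
\]

\begin{lemma}\label{lem:eta}
One can choose sections $\eta_\xi\in C^\infty(\cH)$ for $\xi\in\cS$, and connections $B_2,\dots,B_{n-1}$, with the following properties.
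\begin{enumerate}
\item The harmonic part of $\eta_\xi$ is nonzero, and no nonzero multiple of it is the self-dual part of a rational class.
\item In any solution of \eqref{eq:model} with $\eta=\eta_\xi$ and $\xi(G)=\xi$, we have $k=1$, the class $e=V-L_n$ is special, and $\phi_2,\dots,\phi_{n-1}$ lie in $G$.
\item For $\xi=\xi(E_{n-1})$ and $e=0$, the equations \eqref{eq:SW} with parameter $\eta'_\xi$ have an odd number of solutions, all regular and with $\psi\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\xi$ and suppose that $\eta=\pm r\Omega+O(1)$. Solutions of \eqref{eq:model} are smooth in a suitable gauge. At a maximum of $|\psi|$, the Weitzenb\"ock formula with \eqref{eq:proper} and \eqref{eq:V} gives
\[
\tfrac{n-1}{2n}|\psi|^2\le\tfrac{n-k}{n}r+C,\qquad\text{so}\qquad\sup|\psi|^2\le2r+C .
\]
On the other hand, the trace of \eqref{eq:V} is
\[
\tr\Theta_{A|V}=\tfrac{n-k}{n}\big(\tr\mu(\psi)-k\eta\big)+\tfrac kn\Theta_\theta .
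\]
Pair this with $\pm\Omega$ and integrate. The left side gives a fixed multiple of $c_1(V)\cdot[\omega]$, and $c_1(V)=c_1(E_n)-(n-k)\xi$ does not depend on $r$. Since $|\Omega|^2=2$ and $|\langle\tr\mu(\psi),\Omega\rangle|\le|\psi|^2$, the mean of $|\psi|^2$ is at least $2kr-C$. For large $r$ this forces $k=1$.

When $k=1$, the slope $\xi$ determines $e$ up to torsion, so only finitely many $e$ occur. If $K-e$ is not effective up to torsion, take $\eta'=\eta_0-r\Omega$ with $r$ large. By Theorem~\ref{thm:T}(3) there are then no solutions. Otherwise take $\eta'=r\Omega$ with $r$ large. By Theorem~\ref{thm:T}(2), solutions occur only for effective $e$, and these classes are special. By compactness these conclusions survive a small change of $\eta$. A generic small change gives (1), because $b_+\ge2$ and there are countably many rational classes. It also gives (3), and it makes the Seiberg--Witten moduli spaces of these special classes finite.

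We now have finitely many connections on line bundles $V=L_n+e$, none of which depends on $B_2,\dots,B_{n-1}$. For $2\le j<n$ the Dirac operator on $S^+\otimes L_j^*\otimes V$ has index $I(L_j,V)=0$. For generic $B_j$ it is invertible. To see this, take nonzero elements of its kernel and cokernel. By unique continuation both are nonzero on some open set. Clifford multiplication by a suitable imaginary 1--form then pairs them nontrivially, and adding a small multiple of this form to $B_j$ lowers the dimension of the kernel. With all these operators invertible, the component of $\phi_j$ in $V$ vanishes.
\end{proof}

The projection $\Pi_G$ is defined only at reducible configurations, so we need a substitute defined everywhere. Let $P\ge0$ be the endomorphism of $E$ obtained by contracting $\phi_n\otimes\phi_n^*$ over $S^+\otimes L_n^*$. For $\delta>0$, let $h$ be the unique Hermitian endomorphism of $E$ with
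\begin{equation}\label{eq:h}
\nabla_A^*\nabla_Ah+\tfrac12(Ph+hP)+\delta h=\delta\cdot\mathrm{Id}.
\end{equation}
By uniqueness, $h$ is the identity on every parallel subbundle orthogonal to $\phi_n$.

Choose a smooth function $\beta\colon\BR\to[0,1]$ which is $0$ on $(-\infty,\frac13]$ and $1$ on $[\frac23,\infty)$. Define
\[
H=\beta(h),\qquad t=\frac1{\operatorname{vol}X}\int_X\tr H,\qquad
\rho=\text{harmonic part of }\tfrac{i}{2\pi}\tr(HF_A)\in H^2(X;\BR).
\]
If $H=\Pi_G$ for a parallel subbundle $G$, then $\rho/t=\xi(G)$. For $\xi\in\cS$, take bump functions $\varphi_\xi\colon H^2(X;\BR)\to[0,1]$ with disjoint supports, such that $\varphi_\xi$ is $1$ at $\xi$ and $0$ at every other point of $\Gamma$. Set
\[
\fq_\delta(x)=\beta(t)\sum_{\xi\in\cS}\varphi_\xi(\rho/t)\,\eta_\xi\otimes H_0,
\]
which is understood to be zero when $t\le\frac13$. We use $\fq_\delta$ in the curvature equation and leave the Dirac equations alone. By Lemma~\ref{lem:linear}(2), $H$ converges in $L^2$ when $x$ converges weakly. The curvature converges weakly, so $t$ and $\rho$ converge too. Thus $\fq_\delta$ is a perturbation.

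Let $C_0$ bound $|\eta_\xi\otimes H_0|$ for all $\xi\in\cS$ and all $0\le H\le1$. By Lemma~\ref{lem:compact} there is a $C_1$ such that $|\phi_n|<C_1$ for all solutions of \eqref{eq:main} with $\|\fp\|_{L^\infty}\le C_0+1$. Neither constant depends on $\delta$.

\begin{lemma}\label{lem:delta}
For all sufficiently small $\delta$ the following hold.
\begin{enumerate}
\item Every solution of the instanton problem with perturbation $0$ or $\fq_\delta$ has $t<\frac13$.
\item The monopole problem with perturbation $\fq_\delta$ is good.
\item $H=\Pi_G$ at every split configuration with $|\phi_n|<C_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\delta_i\to0$ and solutions $(x_i,s_i)$ of the problems in (1) or (2). Pass to a weak limit $(x,s)$. Pairing \eqref{eq:h} with $h$ gives
\[
\|\nabla_Ah\|_{L^2}^2+\|h\phi_n\|_{L^2}^2+\delta\|h\|_{L^2}^2=\delta\int\tr h .
\]
So along our sequence $h_i$ is bounded in $L^2$, and the first two terms tend to zero. By Lemma~\ref{lem:linear}(1), a subsequence of $h_i$ converges in $L^2$ and almost everywhere to a parallel endomorphism which kills $\phi_n$. Hence $H_i\to H$, where $H$ is parallel, $0\le H\le1$ and $H\phi_n=0$. Also $t_i$ and $\rho_i$ converge to the quantities $t$ and $\rho$ computed from $H$ and $A$. The limit satisfies
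\begin{equation}\label{eq:limit}
(\Theta_A)_0=s\,\mu(\phi_n)_0+\eta\otimes H_0,\qquad D_A\phi_j=0 .
\end{equation}
Here $\eta=\beta(t)\sum\varphi_\xi(\rho/t)\eta_\xi$, or $\eta=0$ in the unperturbed case. In either case $\eta$ is a multiple of a single $\eta_\xi$.

Let $G'$ and $G''$ be nonzero parallel subbundles on which $H$ acts by constants $\lambda'$ and $\lambda''$. Assume that $s=0$, or that both are orthogonal to $\phi_n$. Take the normalized traces of \eqref{eq:limit} over $G'$ and $G''$, subtract, and pass to harmonic parts. We find that $(\xi(G')-\xi(G''))^+$ is a fixed nonzero multiple of the harmonic part of $(\lambda'-\lambda'')\eta$. By Lemma~\ref{lem:eta}(1) both vanish. With Lemma~\ref{lem:J}(2) this gives
\begin{equation}\label{eq:same}
\xi(G')=\xi(G''),\qquad\text{and}\qquad\lambda'=\lambda''\ \text{ if }\eta\ne0 .
\end{equation}

For (1) we have $s=0$. Decompose the eigenbundles of $H$ into irreducible parallel summands. By \eqref{eq:same} they all have slope $\xi(E)$. Since $\xi(E)\cdot z_1=1/n$, there is only one summand. So $H$ is a scalar, and it is zero because it kills $\phi_n$. Hence $t_i\to0$, which proves (1).

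If (2) fails, we may assume that no $x_i$ is free or split. Then the last spinor of $x_i$ does not generate, so $h_i$ has the eigenvalue $1$ at every point. The same follows for $H$, and so $t\ge1$. In the limit, let $V$ be the subbundle generated by $\phi_n$ and let $G=V^\perp$. Then $H$ vanishes on $V$, so $G\ne0$. Decompose the eigenbundles of $H|_G$ into irreducible parallel summands. By \eqref{eq:same} they have a common slope $\xi\in\Gamma$, and therefore $\rho/t=\xi$.

If $\xi\notin\cS$, then $\eta=0$. In that case $(x,s)$ is an unperturbed solution, which contradicts the definition of $\cS$. So $\xi\in\cS$ and $\eta=\eta_\xi$. Now \eqref{eq:same} gives $H=\Pi_G$, so $(x,s)$ solves \eqref{eq:model}. By Lemma~\ref{lem:eta}(2), $V$ is a line bundle, $V-L_n$ is special, and the other spinors lie in $G$. Finally $\xi\cdot z_1=1/(n-1)$, so $G$ has only one summand. Thus $x$ is split, which contradicts Lemma~\ref{lem:open}.

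For (3), at a split configuration $h=\Pi_G+f\,\Pi_L$, where the function $f$ solves
\[
d^*df+(|\phi_n|^2+\delta)f=\delta .
\]
We have $\int|\phi_n|^2=1$ and $|\phi_n|<C_1$, so the Poincar\'e inequality makes this operator uniformly coercive. Elliptic estimates then give $\sup|f|\le C\delta$, with $C$ depending only on $C_1$ and $X$. So $\beta(f)=0$ for small $\delta$.
\end{proof}

\begin{proposition}\label{prop:step}
$Z_n=Z_{n-1}$ for $2\le n\le N$.
\end{proposition}

\begin{proof}
Fix $\delta$ as in Lemma~\ref{lem:delta}. We perturb the monopole problem so that its solutions form a compact 1--manifold, and we count the boundary points.

\medskip
\noindent\textbf{The split solutions.}
Each Seiberg--Witten solution in Lemma~\ref{lem:eta}(3) gives a connection on $L\cong L_n$. Subtracting it from $\theta$ gives a connection $\theta'$ on $\det E_{n-1}$. By Lemma~\ref{lem:clean}, there is a sum $\fp'$ of elementary perturbations, of arbitrarily small total size, which makes the instanton problem of rank $n-1$ clean for each of these finitely many $\theta'$. For $n=2$ take $\fp'=0$.

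Extend $\fp'$ to a perturbation $\tilde\fp$ in rank $n$ as follows. Keep the formulas \eqref{eq:elem} for $2\le k<n$, put $\tilde\fp_n=0$, and replace each curvature term by
\[
\Big(\hat u\zeta\hat u^*-\tfrac1{n-1}\tr(\hat u\zeta\hat u^*)\otimes H\Big)_0 .
\]
The norm of $\tilde\fp$ is at most a constant times the total size of $\fp'$. At a split configuration each $\hat u$ takes values in $G$. So when $|\phi_n|<C_1$, Lemma~\ref{lem:delta}(3) shows that $\tilde\fp$ equals $\fp'$ on $G$ and vanishes on $L$.

Consider the restricted problem for $\fq_\delta+\tilde\fp$ with $e=0$. On the open set $|\phi_n|<C_1$ it coincides with the following system: the Seiberg--Witten equations of Lemma~\ref{lem:eta}(3), which do not involve $G$, and the instanton problem on $G$ with perturbation $\fp'$. This open set contains all solutions of both problems, and the instanton solutions on $G$ are irreducible. There is an odd number of Seiberg--Witten solutions, all regular, and each contributes $Z_{n-1}$. So the restricted problem with $e=0$ has no solution of positive level, and its mod 2 degree is $Z_{n-1}$.

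Since $\tilde\fp$ is small, the monopole problem for $\fq_\delta+\tilde\fp$ is good. Use Lemma~\ref{lem:clean} to make it clean by a much smaller addition, and call the result $\fq_\delta+\fp$. By semicontinuity, no split solution with $e=0$ and positive level appears while this addition is switched on. So the restricted problem still has degree $Z_{n-1}$.

\medskip
\noindent\textbf{The solutions with $s=0$.}
By Lemma~\ref{lem:delta}(1) and semicontinuity, all solutions of the instanton problems for $\fp$ and for $\fq_\delta+\fp$ have $t<\frac13$. There $\fq_\delta$ vanishes. So these two problems have the same solutions and agree near them. None of these solutions is split, since $t\ge1$ at a split configuration. The degree of the problem at $s=0$ is therefore $Z_n$.

\medskip
\noindent\textbf{The cobordism.}
The whole solution space is now compact and lies in level $0$. Near it we may use ordinary small equivariant perturbations of finite rank, supported in slices for the gauge group, as in \cite[Section 4.3]{DK}. They preserve compactness and the two degrees. First make the restricted problem transverse. It then has finitely many solutions, and their number is $Z_{n-1}$ modulo 2.

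At each of them, the linearization in a slice is the direct sum of the invertible linearization of the restricted problem and a normal operator. The stabilizer acts on the domain and target of the normal operator with weight one, so this operator is complex linear. The normal variables are the off-diagonal part of $A$, the component of $\phi_n$ in $G$, and the components of the other spinors in $L$. By \eqref{eq:I} the complex index is
\[
-I(L,G)-I(G,L)+I(L_n,G)+\sum_{j=2}^{n-1}I(L_j,L)=-I(E_{n-1},L_n)=1 .
\]
Make the normal operator surjective by adding a small complex linear term of finite rank, multiplied by an invariant cutoff function. This does not change the restricted problem. The nearby solutions in the slice then form a disc which the stabilizer rotates, and the quotient is a half-open interval.

All other solutions are free. Make the equations transverse there, and on the boundary $s=0$, by a perturbation supported away from the split solutions. The index is $1$, so the solution space becomes a compact 1--manifold. Its boundary consists of the solutions with $s=0$ and the split solutions. Hence $Z_n+Z_{n-1}=0$ in $\BZ/2$.
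\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first finish the proof of the inequality.

\begin{proof}[Proof of Theorem \ref{thm:ineq}]
Proposition~\ref{prop:step} gives $Z_N=Z_1=1$. So the unperturbed instanton problem of rank $N$ has a solution of some level $\ell\ge0$, since otherwise it would be clean with degree zero. This solution has $(F_A^+)_0=0$, so \eqref{eq:CW} gives $\Delta(E_N)\ge2N\ell\ge0$. The theorem follows from \eqref{eq:Delta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $(M,\omega)$ is minimal with $\kappa=1$ and $\sigma>0$. By \eqref{eq:chih}, $\chi_h(M)\le-1$ and $b_+(M)\ge\sigma\ge8$. After a small deformation and a rescaling, $[\omega]$ is integral. This preserves the class $K_M$, the inequality $K_M\cdot[\omega]>0$, and minimality.

Since $b_+>1$, the class $K_M$ is dual to an embedded, possibly disconnected, symplectic surface \cite[Theorem 0.2]{T2}. It is nonempty because $K_M\cdot[\omega]>0$. A component $C$ of genus $g$ has $K_M\cdot C=C^2$, so $C^2=g-1$ by adjunction. Minimality excludes $g=0$, and the squares of the components add up to $K_M^2=0$. So $M$ contains a symplectic torus $T$ of square zero. Let $T\times D$ be a symplectic product neighborhood, and put
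\[
\nu=\int_T\omega\in\BZ,\qquad k=2\nu+2 .
\]

For $N\ge2$, take a connected $k$--sheeted cover $\Sigma\to D$ which has $2N+2k-2$ simple branch points and is trivial over $\partial D$. The surface $\Sigma$ has genus $N$ and $k$ boundary circles. Attach $k$ copies of $M\setminus(T\times\operatorname{int}D)$ to $T\times\Sigma$. This gives a branched cover $\pi\colon X\to M$. Give $\Sigma$ an area form which agrees with the pulled back form near $\partial\Sigma$ and has the same integral. We obtain a symplectic form $\omega_X$ which is a product on $T\times\Sigma$ and lies in the integral class $\pi^*[\omega]$.

Up to deformation, $X$ is the symplectic sum along tori of $k$ copies of $M$ with the product of $T$ and a closed surface of genus $N$. A symplectic sum of minimal 4--manifolds along surfaces of positive genus is minimal \cite[Theorem 1.1]{Us}, so $X$ is minimal. The ramification formula gives
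\[
K_X=\pi^*K_M+(2N+2k-2)[T].
\]
Hence $K_X^2=0$. Also $\chi(X)=k\chi(M)$, so $\chi_h(X)=k\chi_h(M)$, which is even and at most $-k$. Theorem~\ref{thm:ineq} now yields
\begin{align*}
0&\le-Nk+k\,K_M\cdot[\omega]+(2N+2k-2)\nu+2\\
&=-2N+k\,K_M\cdot[\omega]+(2k-2)\nu+2 .
\end{align*}
Neither $k$ nor $\nu$ depends on $N$, so this is false for large $N$. Therefore $\sigma\le0$.

It remains to check the other conditions for admissibility, which were observed in \cite{BL}. By \eqref{eq:chih}, $\sigma$ is divisible by $8$, and $b_+\ge1$ gives $b_1\ge2+\sigma/4$. By Poincar\'e duality, $b_1-d$ is the rank of the skew form $(\alpha,\alpha')\mapsto\int_M\alpha\cup\alpha'\cup[\omega]$ on $H^1(M;\BR)$, so it is even and nonnegative. Thus every realized triple is admissible. The converse is Theorem~\ref{thm:BL}.
\end{proof}

\section{Other Kodaira dimensions}

Blowing up raises $\chi$, lowers $\sigma$, and preserves $b_1$ and $b_+$. So Theorem~\ref{thm:main}, together with the results of \cite{Bauer,Li} for $\kappa=0$, gives a statement without minimality.

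\begin{corollary}
A closed symplectic 4--manifold with $\kappa=0$ or $\kappa=1$ satisfies $\sigma\le0\le\chi$ and $b_+\ge b_1-1$. In particular, any counterexample to Gompf's conjecture or to the symplectic BMY inequality has $\kappa=2$.
\end{corollary}

Our argument does not cover $\kappa=2$. The condition $K^2=0$ supplied the torus used for the branched covers. It also gave $e^2=0$ for special classes, which made the index \eqref{eq:indsplit} negative. The method bounds $\chi_h$ from below, and $\chi_h\ge0$ is weaker than $\chi\ge0$ when $K^2>0$. This suggests a first step toward Gompf's conjecture in the remaining case.

\begin{quest}
Can instantons of large rank be used to prove $b_+\ge b_1-1$ when $\kappa=2$?
\end{quest}

\end{document}
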